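\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbb{A}^{1}}
\newcommand{\Proj}{\mathbb{P}^{1}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fo}{\mathfrak{o}}

\title{Inertia groups of Galois covers of the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
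Abhyankar's inertia conjecture predicts which subgroups of a finite group $G$ occur as the inertia group at infinity of a connected $G$-Galois \'etale cover of the affine line in characteristic $p$. We prove it for every group whose Sylow $p$-subgroups are elementary abelian, in particular whenever $p^{2}$ does not divide $|G|$. For an arbitrary group $G$, we prove it for the subgroups that contain a Sylow $p$-subgroup of $G$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. Given a finite group $G$ and a subgroup $I$, an analogue of Riemann's existence problem asks for a connected $G$-Galois cover of $\Proj_{k}$, \'etale over $\Aff$, that has $I$ as an inertia group above $\infty$.

Two conditions are necessary. Ramification theory gives $I=P\rtimes\langle\beta\rangle$, where $P$ is a $p$-group and the order of $\beta$ is prime to $p$. The quotient of the cover by the normal closure of $P$ is tame, hence trivial, so the conjugates of $P$ generate $G$. Abhyankar's \textit{inertia conjecture} asserts that there is no other obstruction, see \cite{Ab} and the survey \cite{HOPS}.

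Raynaud proved in \cite{Ra} that every group generated by its $p$-elements is the group of such a cover. Together with a result of Harbater \cite{Ha1}, this settles the case where $I$ is a Sylow $p$-subgroup. It gives no way to prescribe $\beta$, even when $p$ divides $|G|$ only once. The conjecture was proved by Bouw and Pries for $A_{p}$ and $\mathrm{PSL}_{2}(p)$ in \cite{BP}. For $p\equiv 2 \bmod 3$, it was proved by Muskat and Pries for $A_{p+2}$ in \cite{MP}, and by Das for a few more alternating groups of degree at most $p+5$ in \cite{Da}. Partial results for $\mathrm{PSL}_{2}(\ell)$ are given in \cite{Ob}, and the case $\beta=1$ is studied for products of alternating groups in \cite{DK}.

Our strategy has a loose analogue in the work of Gendron and Tahar \cite{GT} on cone spherical metrics with dihedral monodromy. Since the monodromy of such a metric normalizes a circle of rotations, the metric is encoded by a linear object, a differential on a double cover, whose local invariants can be prescribed. A contraction flow then deforms this object to a gluing of standard pieces, and the pieces can be exchanged for others with the same boundary. Here the circle is replaced by a $p$-subgroup $Q$ of $G$, and the differential by an equivariant Artin--Schreier function on a cover with group $N_{G}(Q)/Q$. The monodromy of an arbitrary $G$-cover normalizes no such subgroup. We contract an annulus until it does so at every point of the path between two wild branch points. No theorem of \cite{GT} is used.

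\subsection{Main results}

A \textit{$p'$-element} is an element of order prime to $p$. We write $p(G)$ for the subgroup generated by the $p$-elements of $G$.

\begin{defn}
A subgroup $I$ of $G$ is \textit{admissible} if $I=P\rtimes\langle\beta\rangle$, where $\beta$ is a $p'$-element and $P$ is a $p$-group whose conjugates generate $G$. It \textit{occurs} if it is an inertia group above $\infty$ of a connected $G$-Galois cover of $\Proj_{k}$ that is \'etale over $\Aff$.
\end{defn}

Our first result holds for all groups and all primes.

\begin{thm}\label{thm:Sylow}
Let $G$ be a finite group with $p(G)=G$ and let $S$ be a Sylow $p$-subgroup. For every $p'$-element $\gamma$ normalizing $S$, the subgroup $S\rtimes\langle\gamma\rangle$ occurs.
\end{thm}

This proves the inertia conjecture for every group whose order is not divisible by $p^{2}$. The control of the tame part can also be used to shrink the wild part.

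\begin{thm}\label{thm:elem}
Let $G$ be a finite group whose Sylow $p$-subgroups are elementary abelian. Then every admissible subgroup of $G$ occurs.
\end{thm}

Theorem~\ref{thm:Sylow} does not depend on the classification of finite simple groups. In Theorem~\ref{thm:elem}, the classification serves only to check a group-theoretic hypothesis, which is clear when $N_{G}(S)$ acts irreducibly on $S$. We do not prove the conjecture in general. Our results do not cover the case where $S$ is not elementary abelian and $P$ is smaller than $S$.

The mechanism behind Theorem~\ref{thm:Sylow} is a reciprocity law. The elements $\gamma$ that are realized by possibly disconnected covers form a normal subgroup $N_{0}$ of $N_{G}(S)$. When a cover degenerates, the classes modulo $N_{0}$ of its tame parts must cancel along each connected part of the inseparable locus. We apply this law once in mixed characteristic and once in equal characteristic, and we find that $N_{0}=N_{G}(S)$.

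The paper is arranged as follows.
\begin{itemize}
\item In Section~\ref{sec:types}, we describe covers with monodromy in a normalizer by Artin--Schreier classes, and we use this description to glue covers.
\item In Section~\ref{sec:neutral}, we set up the induction and extend $N_{0}$ to the normalizers of all nontrivial $p$-subgroups.
\item In Section~\ref{sec:deg}, we prove the reciprocity law and construct the two degenerations.
\item In Section~\ref{sec:Sylow}, we prove Theorem~\ref{thm:Sylow}.
\item In Section~\ref{sec:elem}, we prove Theorem~\ref{thm:elem} and compare it with earlier results.
\end{itemize}

\section{From Artin--Schreier classes to covers of prescribed type}\label{sec:types}

This section contains the constructive tools. They are variants of the patching methods of Harbater \cite{Ha1,Ha2}, Raynaud \cite{Ra} and Pop \cite{Po}. Throughout, $G$ is a finite group, $S$ is a Sylow $p$-subgroup and $N=N_{G}(S)$.

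\subsection{Covers and types}

A \textit{$G$-cover} of a curve, an affinoid or a field is a finite \'etale $G$-torsor. It is not assumed to be connected.

We fix a compatible system of primitive roots of unity $\zeta_{m}\in k$, for $m$ prime to $p$. If $\beta$ is a $p'$-element of order $m$, the \textit{Kummer cover} $\cK_{\beta}$ of $\Gm$ is induced from $y^{m}=x$, where $\beta$ acts by $y\mapsto\zeta_{m}y$. The substitution $x\mapsto cx$ preserves its isomorphism class, while $x\mapsto 1/x$ changes it into $\cK_{\beta^{-1}}$.

\begin{defn}\label{def:type}
A cover has \textit{generator} $\beta$ at $a\in\Aff$ if it is isomorphic over $k((x-a))$ to $\cK_{\beta}$ in the variable $x-a$. It has generator $\beta$ at $\infty$ if it is isomorphic to $\cK_{\beta}$ over $k((1/x))$.

Let $Q$ be a $p$-subgroup and let $\beta\in N_{G}(Q)$ be such that $\beta Q$ is a $p'$-element of $N_{G}(Q)/Q$. A $G$-cover has \textit{type} $(Q,\beta)$ if, over $k((1/x))$, it is induced from a $Q\langle\beta\rangle$-cover whose quotient by $Q$ is $\cK_{\beta Q}$. The pair $(Q,\beta)$ is \textit{realizable} if some $G$-cover of $\Aff$ has this type.
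\end{defn}

Generators and types are defined up to conjugation. Every cover has a type in which $Q$ is its wild inertia group at $\infty$. The trivial cover has type $(Q,1)$ for every $Q$.

We use the following form of Grothendieck's theorem \cite[XIII]{SGA}. Let $H$ be a group of order prime to $p$, let $\gamma_{1},\dots,\gamma_{r}\in H$, and let $a_{1},\dots,a_{r}\in k$ be distinct. Then there is an $H$-cover of $\Aff\setminus\{a_{1},\dots,a_{r}\}$ with generator $\gamma_{i}$ at $a_{i}$ and generator $\gamma_{1}\cdots\gamma_{r}$ at $\infty$. It can be taken connected if the $\gamma_{i}$ generate $H$.

\subsection{Discs and circles}\label{sec:discs}

Our constructions take place over the completion $K$ of an algebraic closure of $k((t))$. This is harmless. Indeed, the smooth compactification of a cover over $K$ spreads out over a $k$-variety, together with its group action and its ramification points. On a dense open subset, the number of connected components, the inertia groups and their characters on the tangent lines are constant. Hence there is a cover over $k$ with the same number of components, the same inertia groups, the same generators and the same type.

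Let a cover be defined over $k$. Its restriction to a circle $|x-a|=\rho<1$, with $a\in k$, is a base change of its restriction to $k((x-a))$. Likewise, its restriction to a circle $|x|=\rho>1$ is a base change of its restriction to $k((1/x))$. A connected cover of $\Aff_{k}$ stays connected over every disc $|x|\leq\rho$ with $\rho\geq1$, because its reduction over the unit disc is connected.

Suppose that $\Proj_{K}$ is cut along finitely many circles, and that each piece carries the restriction of an algebraic, possibly branched, cover. If these covers are \'etale and isomorphic over the circles, they glue to an algebraic cover of $\Proj_{K}$, by rigid GAGA (see \cite{FP}).

\subsection{Lifts with prescribed boundary values}\label{sec:AS}

Let $Z$ be an affine curve or an affinoid over $K$, and let $M$ be a finite locally constant sheaf of $\mathbb{F}_{p}$-vector spaces on $Z$. Denote by $\varphi$ the Frobenius of $M\otimes\cO$. The Artin--Schreier sequence gives
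\begin{equation}\label{eq:AS}
H^{1}(Z,M)=\Gamma(Z,M\otimes\cO)/(1-\varphi)\Gamma(Z,M\otimes\cO).
\end{equation}
It also gives $H^{2}(Z,M)=0$ for an affine curve. On an affinoid, every small enough section $g$ has trivial class, since $g=(1-\varphi)\sum_{n\geq0}\varphi^{n}(g)$.

\begin{lem}\label{lem:Runge}
Let $Q$ be a normal $p$-subgroup of a finite group $L$. Let $x_{1},\dots,x_{r}\in K$ be the centers of disjoint closed discs with boundary circles $C_{1},\dots,C_{r}$, and set $X=\Aff_{K}\setminus\{x_{1},\dots,x_{r}\}$. Let $\Sigma$ be an $L/Q$-cover of $X$, and let $\cT_{i}$ be an $L$-cover of $C_{i}$ with $\cT_{i}/Q\simeq\Sigma|_{C_{i}}$. Then there is an $L$-cover $\cT$ of $X$ with $\cT/Q\simeq\Sigma$ and $\cT|_{C_{i}}\simeq\cT_{i}$ for every $i$.

If the inertia group of $\Sigma$ at $\infty$ is $L/Q$, then $\cT$ can be chosen with inertia group $L$ at $\infty$.
\end{lem}

\begin{proof}
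By induction on $|Q|$, we may assume that $Q$ is a minimal normal subgroup of $L$. It is then elementary abelian, and twisting it by $\Sigma$ gives a sheaf $M$ on $X$. Since $H^{2}(X,M)=0$, the cover $\Sigma$ has a lift to $L$, and $H^{1}(X,M)$ acts simply transitively on the classes of lifts. Over $C_{i}$, a given lift differs from $\cT_{i}$ by the class of a section $g_{i}$ of $M\otimes\cO$. The ring $\cO(X)$ is dense in $\prod\cO(C_{i})$, so $\Gamma(X,M\otimes\cO)$ is dense in $\prod\Gamma(C_{i},M\otimes\cO)$. We obtain $\cT$ by twisting the given lift by a section close to all the $g_{i}$.

Assume now that $\Sigma$ has inertia group $L/Q$. By minimality of $Q$, the inertia group of a lift is either $L$ or a complement of $Q$. The lifts of the second kind fall into finitely many classes over $K((1/x))$.

Take a nonzero $g\in\Gamma(X,M\otimes\cO)$ and view it as a vector of functions on $\Sigma$. Let $\nu$ be the order of the pole of $x^{n}g$ above $\infty$. We have $d(x^{n}g)=x^{n}(ng\,dx/x+dg)$, and the second factor is nonzero for a suitable class of $n$ modulo $p$. For large $n$ in this class, $d(x^{n}g)$ has a pole of order greater than $1+\nu/p$. This cannot happen for a function $u-\varphi(u)$ with a pole of order $\nu$, whose differential is $du$. Hence the classes of the sections $\varepsilon x^{n}g$, for $\varepsilon\in K$, are pairwise distinct over $K((1/x))$. We twist $\cT$ by one of them, with $\varepsilon$ small and outside a finite set.
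\end{proof}

\subsection{Exchange of discs}

The next statement replaces a disc around a tame branch point by a disc taken from another cover.

\begin{prop}\label{prop:glue}
Let $Q\subset Q'$ be $p$-subgroups of a subgroup $L\subset G$, with $Q$ normal in $L$. Let $\Sigma$ be an $L/Q$-cover of $\Aff_{k}\setminus\{a_{1},\dots,a_{r}\}$, with generator $\beta_{i}Q$ at $a_{i}$ and of type $(Q'/Q,\gamma Q)$. For each $i$, let $\cT_{i}$ be a $G$-cover over $k$ of type $(Q,\beta_{i})$, with at most tame branch points in $\Aff$.

Then there is a $G$-cover over $k$ of type $(Q',\gamma)$ whose branch points in $\Aff$ correspond bijectively to those of the $\cT_{i}$, with the same generators. It is connected if some $\cT_{i}$ is a connected cover of $\Aff$.
\end{prop}

\begin{proof}
Let $D_{i}$ be the disc $|x-a_{i}|\leq|t|$ and $C_{i}$ its boundary circle. We put $\cT_{i}$ on $D_{i}$ by means of the coordinate $(x-a_{i})/t^{2}$. By Section~\ref{sec:discs}, its restriction to $C_{i}$ is induced from an $L$-cover whose quotient by $Q$ is $\cK_{\beta_{i}Q}\simeq\Sigma|_{C_{i}}$. Lemma~\ref{lem:Runge} gives a lift of $\Sigma$ to $L$ with these boundary values. We induce it to $G$ and exchange its restriction to $D_{i}$ for $\cT_{i}$. The resulting cover has the required properties over $K$, and we specialize it to $k$.
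\end{proof}

\begin{cor}\label{cor:glue}
\leavevmode
\begin{enumerate}
\item Let $\cT$ be a $G$-cover of type $(S,\gamma_{1})$ with at most tame branch points in $\Aff$, and let $\cT'$ be a $G$-cover of $\Aff$ of type $(S,\gamma_{2})$. Then there is a $G$-cover of type $(S,\gamma_{1}\gamma_{2})$ with the same generators in $\Aff$ as $\cT$. It is connected if $\cT'$ is.
\item The elements $\gamma\in N$ for which $(S,\gamma)$ is realizable form a normal subgroup $N_{0}$ of $N$ containing $S$.
\item If $\beta$ is a $p'$-element and a connected $G$-cover of $\Aff$ has type $(Q,\beta)$, then $Q\rtimes\langle\beta\rangle$ occurs.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), we apply Proposition~\ref{prop:glue} with $L=N$ and $Q=Q'=S$. The group $N/S$ has order prime to $p$, so Grothendieck's theorem provides $\Sigma$. Statement (2) follows from (1). For (3), we repeat the proof of Proposition~\ref{prop:glue} with $L=Q\langle\beta\rangle$ and $\Sigma=\cK_{\beta Q}$, using the last assertion of Lemma~\ref{lem:Runge}.
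\end{proof}

Statement (3) is due to Harbater \cite{Ha2}.

\section{Neutral subgroups}\label{sec:neutral}

\subsection{The inductive statement}

The induction requires a version of Theorem~\ref{thm:Sylow} with an additional tame branch point.

\begin{thm}\label{thm:two}
Let $G$ be any finite group. Let $\beta\in G$ be a $p'$-element and let $\gamma\in N$ satisfy $\gamma\equiv\beta$ modulo $p(G)$. Then there is a $G$-cover of $\Gm$ over $k$ with generator $\beta$ at $0$ and of type $(S,\gamma)$.
\end{thm}

If $S=1$, the cover $\cK_{\beta}$ is a solution. \textit{Until the end of Section~\ref{sec:endproof}, we assume that $S\neq1$ and that Theorem~\ref{thm:two} holds for all groups of order less than $|G|$.}

For a $p$-subgroup $Q$, we write $N_{Q}=N_{G}(Q)$. If $S'$ is a Sylow $p$-subgroup of $N_{Q}$, then $S'$ strictly contains $Q$ unless $Q$ is a Sylow $p$-subgroup of $G$. Moreover, the Frattini argument gives
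\begin{equation}\label{eq:Frattini}
N_{Q}=p(N_{Q})\,(N_{Q}\cap N_{S'}).
\end{equation}

\begin{lem}\label{lem:raise}
Let $\cT$ be a $G$-cover of type $(Q,\beta)$ with $Q\neq1$ and with at most tame branch points in $\Aff$. Let $S'$ be a Sylow $p$-subgroup of $N_{Q}$, and let $\gamma\in N_{Q}\cap N_{S'}$ satisfy $\gamma\equiv\beta$ modulo $p(N_{Q})$. Then there is a $G$-cover of type $(S',\gamma)$ with the same generators in $\Aff$ as $\cT$.
\end{lem}

\begin{proof}
The group $N_{Q}/Q$ is smaller than $G$. It therefore has a cover $\Sigma$ of $\Gm$ with generator $\beta Q$ at $0$ and of type $(S'/Q,\gamma Q)$. We apply Proposition~\ref{prop:glue} with $L=N_{Q}$ and $r=1$.
\end{proof}

\subsection{Extension of $N_{0}$ to the other normalizers}

Families of subgroups similar to the following one appear in the theory of endotrivial modules, see \cite{CT,Gr}.

\begin{prop}\label{prop:R}
There are normal subgroups $R(Q)$ of $N_{Q}$, indexed by the nontrivial $p$-subgroups $Q$ of $G$ and compatible with conjugation, such that:
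\begin{enumerate}
\item $R(Q)$ contains $p(N_{Q})$, and $R(S)=N_{0}$;
\item if $(Q,\beta)$ is realizable, then $\beta\in R(Q)$;
\item if $Q\subset Q'$ and $g\in N_{Q}\cap N_{Q'}$, then $g\in R(Q)$ if and only if $g\in R(Q')$.
\end{enumerate}
\end{prop}

\begin{proof}
We use descending induction on $|Q|$. For Sylow subgroups we take the conjugates of $N_{0}$. Otherwise, we choose a Sylow $p$-subgroup $S'$ of $N_{Q}$ and set
$$A=N_{Q}\cap N_{S'},\qquad R(Q)=p(N_{Q})\,(R(S')\cap A).$$
By \eqref{eq:Frattini}, this subgroup is normal in $N_{Q}$. It follows that it does not depend on $S'$ and that the construction is compatible with conjugation. Property (1) is clear.

Suppose that $(Q,\beta)$ is realizable, and choose $\gamma\in A$ with $\gamma\equiv\beta$ modulo $p(N_{Q})$. By Lemma~\ref{lem:raise}, the pair $(S',\gamma)$ is realizable. Hence $\gamma\in R(S')$ and $\beta\in R(Q)$, which proves (2). For $\beta=1$, the same argument shows that $p(N_{Q})\cap A\subset R(S')$. Therefore
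\begin{equation}\label{eq:RA}
R(Q)\cap A=R(S')\cap A.
\end{equation}

It remains to prove (3) for $Q'\neq Q$. The group $Q'\cap N_{Q}$ strictly contains $Q$ and is normalized by $g$. By induction, (3) holds for the pair $Q'\cap N_{Q}\subset Q'$, so we may assume that $Q'\subset N_{Q}$. We now use a second descending induction, on $|Q'|$. If $Q'$ is a Sylow $p$-subgroup of $N_{Q}$, the claim is \eqref{eq:RA}.

Otherwise, a Sylow $p$-subgroup $Q''$ of $A'=N_{Q}\cap N_{Q'}$ strictly contains $Q'$. By the Frattini argument, we can write $g=ug'$ with $u\in p(A')$ and $g'\in A'\cap N_{Q''}$. By (1), the element $u$ lies in both $R(Q)$ and $R(Q')$. The second induction shows that $g'\in R(Q)$ if and only if $g'\in R(Q'')$. The first one shows that this holds if and only if $g'\in R(Q')$.
\end{proof}

\begin{defn}
Let $J\subset G$ be a subgroup whose Sylow $p$-subgroup $J_{p}$ is normal and nontrivial. We say that $J$ is \textit{neutral} if $J\subset R(J_{p})$.
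\end{defn}

Proposition~\ref{prop:R} has the following consequences.
\begin{itemize}
\item For any nontrivial normal $p$-subgroup $Q$ of $J$, the group $J$ is neutral if and only if $J\subset R(Q)$.
\item Every nontrivial $p$-subgroup is neutral.
\item If a $G$-cover of $\Aff$ is wildly ramified at $\infty$, its inertia groups are neutral.
\end{itemize}

\section{Degenerations and reciprocity}\label{sec:deg}

In this section, neutrality is propagated along the special fibre of a semistable model. The use of such models for covers of the affine line goes back to Raynaud \cite{Ra}. Degenerations in equal characteristic were studied by Pries \cite{Pr}.

\subsection{Semistable models}

Let $\fo$ be a complete discrete valuation ring with residue field $k$. Its fraction field $F$ may have characteristic $0$ or $p$. Let $Y$ be the smooth compactification of a $G$-cover of $\Proj_{F}\setminus B$, where $B$ is finite. After a finite extension of $F$, the curve $Y$ has a $G$-equivariant semistable model $\cY$ with the following properties (see \cite{Ra,Li}):
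\begin{itemize}
\item the points above $B$ specialize to distinct smooth points;
\item no element of $G$ exchanges the two branches of a node;
\item $\cX=\cY/G$ is a semistable model of $\Proj_{F}$ dominating $\Proj_{\fo}$.
\end{itemize}
The special fibre of $\cX$ is a tree of projective lines.

For a component $V$ of the special fibre of $\cY$, let $G_{V}$ be its stabilizer and let $Q_{V}$ be the subgroup acting trivially on $V$. The group $Q_{V}$ is a $p$-group, and it is trivial exactly when $\cY\to\cX$ is \'etale at the generic point of $V$. We call the image of $V$ \textit{separable} if $Q_{V}=1$, and \textit{inseparable} otherwise.

The stabilizer $J_{y}$ of a closed point $y\in V$ contains $Q_{V}$ as a normal subgroup. Since $J_{y}/Q_{V}$ acts faithfully on a smooth branch, $J_{y}$ has a normal Sylow $p$-subgroup. If $y$ is the specialization of a point above $B$, then $J_{y}$ is the inertia group of that point. At any other smooth point, $J_{y}$ is a $p$-group, because an automorphism of order prime to $p$ of an open disc has a fixed point.

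Let $E$ be a separable component, and let $\cX_{E}\simeq\Proj_{\fo}$ be the model obtained by contracting the other components. The components $V$ above $E$ form a branched $G$-cover of $E$, whose inertia groups are the groups $J_{y}$.

\begin{lem}\label{lem:sep}
Let $e$ be a closed point of a separable component $E$.
\begin{enumerate}
\item If no point of $B$ specializes to $e$ in $\cX_{E}$, the cover of $E$ is \'etale at $e$.
\item Assume that $F$ has characteristic $0$ and that exactly one point of $B$ specializes to $e$ in $\cX_{E}$. Then the inertia groups above this point have order prime to $p$, and they are also the inertia groups above $e$.
\end{enumerate}
\end{lem}

\begin{proof}
The normalization of the regular scheme $\cX_{E}$ in $Y$ is \'etale at the generic point of $E$. Statement (1) is the purity of the branch locus \cite[X]{SGA}, and statement (2) is Abhyankar's lemma \cite[XIII, \S5]{SGA}.
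\end{proof}

\subsection{The reciprocity law}

Let $W$ be a connected component of the union of the inseparable components. A point of $W$ is \textit{neutral} if the groups $J_{y}$ above it are neutral. It is an \textit{exit} if it is the specialization of a point of $B$, or if it also lies on a separable component.

Consider an exit of the second kind, and suppose that no point of $B$ specializes to the subtree beyond it. By Lemma~\ref{lem:sep}(1), the adjacent separable component carries a $G$-cover of an affine line, which is wildly ramified at the exit. Hence \textit{such an exit is neutral}.

\begin{prop}\label{prop:recip}
If all the exits of $W$ but at most one are neutral, then all of them are.
\end{prop}

\begin{proof}
Let $E$ be a component of $W$ and let $V$ be a component above it. The group $G_{V}$ normalizes $Q_{V}$. Set $G'=G_{V}\cap R(Q_{V})$. This normal subgroup contains $Q_{V}$ and all the $p$-elements of $G_{V}$. Hence $V/G'\to V/G_{V}$ is a Galois cover of degree prime to $p$. Its base is purely inseparable over $E$, so it is a projective line. The inertia group at the image of $y$ is the image of $J_{y}$ in $G_{V}/G'$, which is trivial exactly when $J_{y}$ is neutral.

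A connected tame cover of $\Proj$ with at most one branch point is trivial. Therefore, if all the points of $E$ but at most one are neutral, then all of them are. The smooth points of $W$ that are not exits are neutral, since their stabilizers are $p$-groups. We conclude by induction, going from the leaves of the tree $W$ towards the remaining exit.
\end{proof}

\subsection{Reduction from characteristic zero}

\begin{prop}\label{prop:zero}
For every $p'$-element $\beta\in G$, there is a $G$-cover of $\Gm$ over $k$ that has generator $\beta$ at $0$ and is wildly ramified at $\infty$. If $\beta\in p(G)$, its inertia groups at $\infty$ can be taken neutral.
\end{prop}

\begin{proof}
If $\beta=1$, we induce an Artin--Schreier cover of $\Aff$. Assume that $\beta\neq1$. We choose a relation
$$\beta\,\tau_{1}\cdots\tau_{r}\,\beta'=1,\qquad r\geq1,$$
in which the $\tau_{j}$ are nontrivial $p$-elements. If $\beta\in p(G)$, we can take $\beta'=1$. Otherwise we take $\beta'=\beta^{-1}$, $r=2$ and $\tau_{2}=\tau_{1}^{-1}$.

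Let $x_{1},\dots,x_{r}$ be Witt vectors over $k$ with distinct nonzero reductions. By Riemann's existence theorem, there is a $G$-cover in characteristic $0$ with these branch cycles at $0,x_{1},\dots,x_{r},\infty$. Let $B$ be its branch locus, and take a semistable model as above. Let $E_{0}$ be the component coming from $\Proj_{\fo}$.

Let $E$ be a component on the path from $E_{0}$ to the specialization of $x_{j}$, including $E_{0}$ itself. In $\cX_{E}$, no other point of $B$ has the same specialization as $x_{j}$. Since $p$ divides the order of $\tau_{j}$, Lemma~\ref{lem:sep}(2) shows that $E$ is inseparable. Hence all the $x_{j}$ specialize to the connected inseparable part $W$ that contains $E_{0}$. They give neutral exits.

The point $0$ does not specialize to $W$, because its inertia groups have order prime to $p$. The path from $E_{0}$ to its specialization therefore leaves $W$ at an exit $e$ and enters a separable component $E$. In $\cX_{E}$, all the points of $B\setminus\{0\}$ specialize to $e$. By Lemma~\ref{lem:sep}, the cover of $E$ is a $G$-cover of $\Gm$ with inertia group $\langle\beta\rangle$ at $0$, and it is wildly ramified at $e=\infty$. If $\beta'=1$, every exit other than $e$ is neutral. Then $e$ is neutral by Proposition~\ref{prop:recip}.

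The generator at $0$ is a generator of the group $\langle\beta\rangle$. We turn it into $\beta$ by a pullback $x\mapsto x^{b}$ with $b$ prime to $p$. This replaces the inertia group at $\infty$ by a subgroup with the same wild part, so it preserves neutrality.
\end{proof}

\subsection{Contraction of an annulus}

We need to know how far the inseparable locus extends from a wild branch point. The next lemma is a form of the convexity of the discriminant function (compare \cite{Lu}). We give a direct proof.

\begin{lem}\label{lem:depth}
Assume that $\fo$ contains $k$. Let $\cT$ be a $G$-cover of $\Gm$ over $F$. Suppose that its restriction to $F((1/x))$ is the base change of a wildly ramified $G$-cover of $k((1/x))$. Then, for every $c\in F$ with $|c|>1$, the cover $\cT$ is not \'etale at the Gauss valuation of radius $|c|$.
\end{lem}

\begin{proof}
Suppose that it is, and set $z=c/x$. Let $\Lambda$ be the local ring of $\fo[z]$ at the point $z=0$ of the special fibre, and let $\Lambda'$ be its normalization in $\cT$. The ring $\Lambda'$ is normal of dimension two, so it is free over $\Lambda$ of rank $d=|G|$. It is \'etale at every prime of height one other than $(z)$. Its discriminant is therefore $z^{\delta}$ times a unit of $\Lambda$, for some $\delta$.

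Let $n$ be the ramification index at $\infty$. By hypothesis,
$$\Lambda'\otimes_{\Lambda}F[[z]]=\prod_{j=1}^{d/n}F[[y_{j}]],$$
where $1/x$ is a series of order $n$ in $k[[y_{j}]]$. The elements $y_{j}^{i}$ with $0\leq i<n$ form a basis over $F[[z]]$. Its discriminant lies in $x^{-\delta}k[[1/x]]^{\times}$. As a series in $z$, this discriminant has a leading coefficient of absolute value $|c|^{-\delta}$. Since the ramification is wild, we have $\delta>d-d/n$.

The module $\Lambda'/z\Lambda'$ is an $\fo$-lattice in $\prod_{j}F[y_{j}]/(y_{j}^{n})$. We choose a basis of it adapted to the filtration by the order of vanishing, and lift it to a basis of $\Lambda'$. For each $i<n$, this basis has $d/n$ elements of \textit{level} $i$, which vanish to order at least $i$ at every point above $z=0$.

Let $b$ be an element of level $i$. By normality, $b^{n}/z^{i}$ belongs to $\Lambda'$, so its values at the points above $z=0$ lie in $\fo$. It follows that the coefficient of $y_{j}^{i}$ in $b$ has absolute value at most $|c|^{i/n}$. At $z=0$, the matrix expressing our basis in terms of the $y_{j}^{i}$ is block triangular, and these coefficients form its diagonal blocks. Its determinant thus has absolute value at most $|c|^{(d-d/n)/2}$.

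Consequently, the leading coefficient of the discriminant of $\Lambda'$ has absolute value at most $|c|^{d-d/n-\delta}<1$. This is a contradiction, since that coefficient is a unit.
\end{proof}

\begin{prop}\label{prop:contract}
Let $\cA$ and $\cB$ be $G$-covers of $\Gm$ over $k$, with generators $\beta^{-1}$ and $\beta$ at $0$. Assume that both are wildly ramified at $\infty$. If the inertia groups of $\cA$ at $\infty$ are neutral, then so are those of $\cB$.
\end{prop}

\begin{proof}
Let $\cA_{t}$ be the pullback of $\cA$ by $x\mapsto t/x$. Over the annulus $|t|<|x|<1$, both $\cA_{t}$ and $\cB$ are isomorphic to $\cK_{\beta}$. We glue them along a circle of this annulus. This gives a $G$-cover $\cT$ of $\Gm$ over $K$ such that
\begin{equation}\label{eq:ends}
\cT\simeq\cA_{t}\ \text{ over } K((x)),\qquad \cT\simeq\cB\ \text{ over } K((1/x)).
\end{equation}

We now contract the annulus until its two ends have crossed. A henselian discretely valued field and its completion have the same finite \'etale covers. Hence the isomorphisms \eqref{eq:ends} are defined over punctured \'etale neighborhoods of $0$ and $\infty$. The cover $\cT$ and these isomorphisms are thus defined over a finitely generated $k(t)$-algebra. By the Nullstellensatz, a cover with the properties \eqref{eq:ends} exists over a finite extension of $k(t)$. Let $F$ be the completion of this extension at a \textit{pole} of $t$. From now on $|t|>1$.

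We take a semistable model with $B=\{0,\infty\}$. The components on the path between the specializations of $0$ and $\infty$ correspond to Gauss valuations. By Lemma~\ref{lem:depth}, those of radius greater than $1$ are inseparable. By the same lemma in the coordinate $t/x$, so are those of radius less than $|t|$. Since $|t|>1$, the whole path lies in a single connected inseparable part $W$.

The exit given by $0$ is neutral by hypothesis. The exits that lie on separable components are neutral, since no point of $B$ lies beyond them. By Proposition~\ref{prop:recip}, the exit given by $\infty$ is neutral.
\end{proof}

\section{Inertia groups containing a Sylow subgroup}\label{sec:Sylow}

\subsection{End of the induction}\label{sec:endproof}

\begin{prop}\label{prop:N0}
The subgroup $N_{0}$ contains $N\cap p(G)$.
\end{prop}

\begin{proof}
Since $S\subset N_{0}$, it is enough to consider a $p'$-element $\gamma\in N\cap p(G)$. Let $m$ be its order. Proposition~\ref{prop:zero} gives a cover $\cA$ with generator $\gamma^{-1}$ at $0$ and with neutral inertia groups at $\infty$.

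Let $M\neq1$ be the $p$-torsion subgroup of the center of $S$. Choose an eigenvector $v\in M\otimes k$ of $\gamma$. Then choose an integer $n>0$, prime to $p$, such that $v\otimes y^{n}$ is invariant under $\gamma$, where $y^{m}=x$. By \eqref{eq:AS}, which also holds over $k$, this section defines a lift of $\cK_{\gamma}$ to $M\rtimes\langle\gamma\rangle$. Over the $y$-line, this lift is \'etale at $0$. It is ramified at $\infty$ because $n$ is prime to $p$.

The induced $G$-cover $\cB$ therefore has generator $\gamma$ at $0$. Its inertia group at $\infty$ is $M'\rtimes\langle\gamma'\rangle$, where $1\neq M'\subset M$ and $\gamma'\in M\gamma$. By Proposition~\ref{prop:contract}, we have $\gamma'\in R(M')$. Since $\gamma'$ normalizes both $M'$ and $S$, Proposition~\ref{prop:R}(3) gives $\gamma'\in R(S)=N_{0}$. Hence $\gamma\in N_{0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
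By Proposition~\ref{prop:zero}, there is a $G$-cover of $\Gm$ with generator $\beta$ at $0$ whose type involves a nontrivial $p$-subgroup. Repeated use of Lemma~\ref{lem:raise} enlarges this subgroup to a Sylow $p$-subgroup. We obtain a cover of $\Gm$ with generator $\beta$ at $0$ and of type $(S,\gamma_{1})$ for some $\gamma_{1}\in N$.

Its quotient by $p(G)$ has degree prime to $p$, so it is a Kummer cover. Hence $\gamma_{1}$ and $\beta$ are conjugate in $G/p(G)$. Since $G=p(G)N$, we can conjugate $\gamma_{1}$ in $N$ and assume that $\gamma_{1}\equiv\beta\equiv\gamma$ modulo $p(G)$. By Proposition~\ref{prop:N0}, the pair $(S,\gamma_{1}^{-1}\gamma)$ is realizable. Corollary~\ref{cor:glue}(1) then gives the required cover.
\end{proof}

\subsection{Connected covers}

\begin{proof}[Proof of Theorem~\ref{thm:Sylow}]
Raynaud's theorem \cite{Ra} states that every finite group with $p(G)=G$ has a connected $G$-cover of $\Aff_{k}$. We pull such a cover back by $x\mapsto x^{m}$, where $m$ is the order of the tame part of its inertia group. The result has type $(S,1)$. It is still connected, because $G$ has no nontrivial quotient of order prime to $p$.

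By Theorem~\ref{thm:two} with $\beta=1$, the pair $(S,\gamma)$ is realizable. Corollary~\ref{cor:glue}(1) gives a connected cover of $\Aff$ of type $(S,\gamma)$, and Corollary~\ref{cor:glue}(3) shows that $S\rtimes\langle\gamma\rangle$ occurs.
\end{proof}

\section{Elementary abelian Sylow subgroups}\label{sec:elem}

In this section, $p(G)=G$ and $S\neq1$ is elementary abelian. We write $S$ additively when it is viewed as a vector space.

\subsection{Shrinking the wild part}

The idea is to use a connected $N/S$-cover, whose branch points can now be filled in by Theorem~\ref{thm:Sylow}. An $S$-valued function on this cover may have its poles in a different conjugate of $P$ at each point above $\infty$. If these conjugates span $S$, we keep enough freedom to prescribe boundary values.

\begin{prop}\label{prop:shrink}
Let $P$ be a subgroup of $S$ whose conjugates under $N$ generate $S$. Then $P\rtimes\langle\beta\rangle$ occurs for every $p'$-element $\beta\in N_{P}$.
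\end{prop}

\begin{proof}
\textit{The outer piece.} The group $S$ is a Sylow $p$-subgroup of $N_{P}$. By \eqref{eq:Frattini}, there is a $p'$-element $\gamma\in N_{P}\cap N$ with $\gamma\equiv\beta$ modulo $p(N_{P})$. Let $m$ be its order.

We apply Theorem~\ref{thm:two} to the group $N_{P}/P$ and to the images of $\beta^{-1}$ and $\gamma^{-1}$, and we substitute $1/x$ for $x$. This gives an $N_{P}/P$-cover $\Sigma'$ of $\Gm$ with generator $\beta P$ at $\infty$. Over $k((x))$, it is induced from a lift of $\cK_{\gamma}$ to $(S/P)\rtimes\langle\gamma\rangle$. This lift is the Artin--Schreier class of a $\gamma$-invariant element $h\in(S/P)\otimes k((y))$, where $y^{m}=x$. The regular part of $h$ has trivial class, so we may assume that $h$ is a polynomial in $1/y$.

Let $C$ be the circle $|x|=|t|$, where again $|t|<1$. We are going to construct a connected $G$-cover of the disc $|x|\leq|t|$ with the following property:
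\begin{itemize}
\item[$(*)$] over $C$, it is induced from a lift of $\cK_{\gamma}$ to $S\rtimes\langle\gamma\rangle$ whose quotient by $P$ is the class of $h$.
\end{itemize}
This will be enough. Indeed, Lemma~\ref{lem:Runge} with $L=N_{P}$ and $Q=P$ then gives a lift of $\Sigma'$ to $N_{P}$ with the same boundary value on $C$. Gluing along $C$, we get a connected $G$-cover of $\Aff$ of type $(P,\beta)$, and Corollary~\ref{cor:glue}(3) applies.

\smallskip
\textit{The inner pieces.} By the Schur--Zassenhaus theorem, $N=S\rtimes H$ with $\gamma\in H$. We choose generators $\gamma_{1},\dots,\gamma_{r}$ of $H$ whose product is $\gamma$. In the coordinate $x'=x/t^{2}$, let $\Sigma$ be a connected $H$-cover defined over $k$, with generator $\gamma_{i}$ at a point $a_{i}$ and generator $\gamma$ at $\infty$. We also write $\Sigma$ for its smooth compactification.

Let $D_{i}$ be the disc $|x'-a_{i}|\leq|t|$, let $C_{i}$ be its boundary circle, and let $Z$ be the preimage of $\bigcup C_{i}$ in $\Sigma$. By Theorem~\ref{thm:Sylow}, there is a connected $G$-cover of $\Aff$ of type $(S,\gamma_{i})$. We put it on $D_{i}$ as in the proof of Proposition~\ref{prop:glue}. Over $C_{i}$, it is induced from a lift of $\Sigma$ to $N$. By \eqref{eq:AS}, these lifts are given by an $H$-invariant function $g^{*}\in S\otimes\cO(Z)$.

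The preimage in $\Sigma$ of the disc $|x|\geq|t|$ is a disjoint union of closed discs $U_{\sigma}$, indexed by the points $\sigma$ above $\infty$. One of these points, say $\sigma_{0}$, has stabilizer $\langle\gamma\rangle$, and $U_{\sigma_{0}}$ has the coordinate $1/y$. We lift $h$ to a $\gamma$-invariant element of $S\otimes\cO(U_{\sigma_{0}})$, which is possible since $m$ is prime to $p$. By $H$-equivariance, this extends $g^{*}$ to all the discs $U_{\sigma}$.

For $\sigma=u\sigma_{0}$ with $u\in H$, we set $P_{\sigma}=uPu^{-1}$. This is well defined because $\gamma$ normalizes $P$. By hypothesis, the subspaces $P_{\sigma}$ span $S$. We choose a basis $v_{1},\dots,v_{n}$ of $S$ with $v_{j}\in P_{\sigma_{j}}$ for some points $\sigma_{j}$ above $\infty$, and we write $g^{*}=\sum v_{j}\otimes g_{j}^{*}$.

\smallskip
\textit{Approximation.} Let $Z_{j}$ be the union of $Z$ and of the discs $U_{\sigma}$ with $\sigma\neq\sigma_{j}$. We claim that the rational functions on $\Sigma$ with poles only at $\sigma_{j}$ and above the $a_{i}$ are dense in $\cO(Z_{j})$.

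By Riemann--Roch, there is a function $f$ defined over $k$ whose only pole is $\sigma_{j}$ and which vanishes at all the other points above $\infty,a_{1},\dots,a_{r}$. For $\lambda<1$ close to $1$, the affinoid $\{|f|\leq\lambda\}$ is a disjoint union of closed discs centered at the zeros of $f$. Each component of $Z_{j}$ is a concentric disc or circle in one of them, and distinct components lie in distinct discs. The ring $\cO(\Sigma\setminus\{\sigma_{j}\})$ is finite over $K[f]$, so it is dense in the algebra of $\{|f|\leq\lambda\}$. Adjoining the functions $1/(x'-a_{i})$ gives a dense subring of $\cO(Z_{j})$, which proves the claim.

We choose such a function $g_{j}$ close to $g_{j}^{*}$ on $Z_{j}$, and we set $g=\sum v_{j}\otimes g_{j}$. Then $g$ is close to $g^{*}$ on $Z$. On each disc $U_{\sigma}$, it is close to $g^{*}$ modulo $P_{\sigma}$, since the only coordinates that are not controlled there are those with $\sigma_{j}=\sigma$. Both properties are invariant under $H$, whose order is prime to $p$. After averaging, we may therefore assume that $g$ is $H$-invariant.

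The class of $g$ defines a lift of $\Sigma$ to $N$ over the complement of the $a_{i}$ in $\Aff$. Close sections have the same class on an affinoid. Hence this lift has the prescribed boundary values on the $C_{i}$, and the induced $G$-cover satisfies $(*)$. We exchange its restrictions to the $D_{i}$ for the connected covers chosen above. This gives the required connected cover of the disc $|x|\leq|t|$.
\end{proof}

\subsection{Admissible subgroups}

A subgroup $T$ of $S$ is \textit{strongly closed} if every element of $S$ that is conjugate in $G$ to an element of $T$ lies in $T$. We use the following consequence of the classification of these subgroups, due to Foote \cite{Fo} for $p=2$ and to Flores and Foote \cite{FF} for odd $p$. For odd $p$, it relies on the classification of finite simple groups.

\begin{thm}[\cite{Fo,FF}]\label{thm:FF}
If a strongly closed $p$-subgroup of a finite group is not a Sylow $p$-subgroup of its normal closure, then the group has a simple section whose Sylow $p$-subgroups are not elementary abelian.
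\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:elem}]
We may assume that $G\neq1$. Let $P\rtimes\langle\beta\rangle$ be admissible, so that $p(G)=G$. After conjugation, $P\subset S$. Let $T$ be the subgroup generated by the conjugates of $P$ under $N$. Since $S$ is abelian, Burnside's lemma shows that two elements of $S$ that are conjugate in $G$ are conjugate in $N$. Hence $T$ is strongly closed. Its normal closure is $G$, and every section of $G$ has elementary abelian Sylow $p$-subgroups. Theorem~\ref{thm:FF} gives $T=S$, and Proposition~\ref{prop:shrink} applies.
\end{proof}

\subsection{Comparison}

To our knowledge, the inertia conjecture was previously known for nonabelian simple groups only in individual families, such as those of \cite{BP,MP,Da}. The Sylow $p$-subgroups of $\mathrm{PSL}_{2}(p)$, and those of $A_{d}$ for $p\leq d<2p$ and $p$ odd, have order $p$. These cases therefore follow from Theorem~\ref{thm:Sylow}, with no congruence condition on $p$. Theorem~\ref{thm:elem} extends them to $A_{d}$ for all $d<p^{2}$, and to $\mathrm{PSL}_{2}(q)$ for every power $q$ of $p$. For a fixed group $G$, it applies to every prime $p$ such that $p^{2}\nmid|G|$.

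On the other hand, the constructions of \cite{BP,MP} give covers with explicit small conductors. Our approximation arguments give no bound on the conductor.

\end{document}
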